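\documentclass[final]{siamltex}
\usepackage{amsmath,amsfonts}
\newtheorem{assump}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}

\title{Generic Regularity of Free Boundaries for Optimal Stopping of Multi-dimensional Jump Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
This paper studies the free boundary of an optimal stopping problem for almost every value of a constant added to the cost. For controlled jump diffusions in $\R^n$, with no ellipticity and no monotonicity, it first shows that all these free boundaries lie in level sets of one semiconcave function. It then deduces that almost every one of them is a Lipschitz surface outside a closed set of zero $(n-2)$-dimensional measure. Finally, it improves Lipschitz to $C^{1,\gamma}$ for L\'evy processes with a Brownian part and for uniformly elliptic stable operators of any order. In the plane, this proves Schaeffer's conjecture on generic regularity for the obstacle problem for all such stable operators. To our knowledge, only the case of the fractional Laplacian was known.
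\end{abstract}

\section{Introduction}
This paper concerns the free boundary of the stopping problem (\ref{value}) for the $n$-dimensional jump diffusion (\ref{SDE}), and that of the related obstacle problem (\ref{obstacle}). Both contain a real parameter $\lambda$, a constant added to the data. The aim is to show that the free boundary is regular for almost every $\lambda$.

An optimal stopping rule is described by its free boundary, and the usual verification theorems assume that this boundary is a Lipschitz surface (see {\O}ksendal and Sulem \cite{OS}). Smooth data do not guarantee this. Singular points occur already for the Laplacian, and in nonlocal problems the non-regular points can have infinite $(n-1)$-dimensional measure \cite{FR21}. Schaeffer \cite{Sch} conjectured in 1974 that singularities are absent for generic data. For the Laplacian, with a sign condition on the obstacle, this was proved by Monneau \cite{Mon} for $n=2$ and by Figalli, Ros-Oton and Serra \cite{FRS} for $n\le4$. For the fractional Laplacian, Fern\'andez-Real and Ros-Oton \cite{FR21} showed that the non-regular set is generically at most $(n-2)$-dimensional. It is generically empty for $n\le3$, by Fern\'andez-Real and Torres-Latorre \cite{FT} in the case of order one and by Carducci and Colombo \cite{CC} for all orders.

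These proofs rest on monotonicity formulas. In the nonlocal case the formulas come from the extension problem, and so are tied to the fractional Laplacian. For general stable operators, Caffarelli, Ros-Oton and Serra \cite{CRS} identified a class of regular points, near which the free boundary is $C^{1,\gamma}$; higher regularity there is due to Abatangelo and Ros-Oton \cite{AR}. We know of no comparable bound on the remaining, degenerate, points, even for generic obstacles in the plane. (See \cite[Chapter 4]{FRbook} for this theory and its open problems.) In the probabilistic literature, regularity of the boundary is derived from structural assumptions that supply a direction of monotonicity; see \cite{LS,Pes,DS} and, recently, \cite{JKPR}.

Our tool has an analogue in impulse control. Chen and Guo \cite{CG}, building on \cite{GW,DGW}, study the intervention operator
\[
MV(x)=\inf_\xi\,\{V(x+\xi)+B(\xi)\}.
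\]
They freeze a minimizing $\xi$, move $x$, and use the fact that minimizers land in a set where second derivatives are under control. This makes $MV$ semiconcave, whatever $V$ does elsewhere. We study a different infimum. For a L\'evy process with running cost $f$, the value of $\lambda$ at which $x$ leaves the stopping region is
\[
\Gamma(x)=\inf_\mu\int f(x+\xi)\,\mu(d\xi),
\]
where $\mu$ runs over the normalized occupation measures of the stopped process. This is the index of Gittins \cite{Git}; see also \cite{Kar,BE}. It can be read as an intervention operator with random impulses, and it is semiconcave, like $MV$. Generic regularity then becomes a Sard theorem for $\Gamma$, and no monotonicity formula is needed.

\paragraph{Our Results.}
We treat the index, the geometry of its level sets, and their further regularity.

\begin{romannum}
\item First, the index is semiconcave for general controlled jump diffusions. Second difference estimates by coupling are classical for value functions \cite{FS}. The index is a ratio whose denominator can be arbitrarily small, so the estimate has to be proportional to the expected duration of the strategy.

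\item Second, for almost every $\lambda$ the free boundary is a Lipschitz surface outside a closed $\HH^{n-2}$-null set, which is empty when $n\le2$. Degenerate and fully nonlinear Bellman operators are included. An example shows that in this generality the exceptional set cannot be removed when $n=3$. The result also applies to impulse control, for almost every fixed cost.

\item Third, the Lipschitz part is $C^{1,\gamma}$ for two classes of operators. For L\'evy processes with a Brownian part, we need no sign condition on the data, in contrast with \cite{Mon,FRS}. For stable operators with arbitrary bounded and positive anisotropy, the degenerate points form an $\HH^{n-2}$-null set for almost every $\lambda$. This settles Schaeffer's conjecture for these operators in the plane.

We do not prove the conjecture for them when $n\ge3$. For the Laplacian and the fractional Laplacian themselves, the bounds of \cite{FRS,FT,CC} are better than ours.
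\end{romannum}

\section{Problem Formulation and Main Results}

\subsection{Problem formulation}

\paragraph{Stopping problem.}
Fix $T\in(0,\infty]$ and $r\ge0$. A filtered probability space carries a Brownian motion $W$ and a Poisson random measure $N$ with intensity $dt\,\rho(dz)$, where $\rho(\{|z|\ge1\})<\infty$. Let $\widetilde N$ be the compensated measure.

\begin{definition}
A strategy is a pair $\pi=(a,\tau)$, where $a$ is a predictable process with values in a fixed Polish space and $\tau\le T$ is a stopping time.
\end{definition}

The set of strategies does not depend on the initial state $x$. Uncontrolled problems correspond to a control space with one point. The state follows
\begin{align}\label{SDE}
X_t=x&+\int_0^t b(X_v,v,a_v)\,dv+\int_0^t\sigma(X_v,v,a_v)\,dW_v\\
&+\int_0^t\!\!\int_{|z|\ge1} j_1(v,z,a_v)\,N(dv,dz)+\int_0^t\!\!\int j_2(X_{v-},v,z,a_v)\,\widetilde N(dv,dz).\nonumber
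\end{align}
No moments of $j_1$ are required, so every L\'evy process is of this form. Put
\[
J[x,\pi]=\E\int_0^\tau e^{-rt}f(X_t,t,a_t)\,dt,\qquad \Theta[\pi]=\E\int_0^\tau e^{-rt}\,dt .
\]
For $\lambda\in\R$, the value function is
\begin{equation}\label{value}
V_\lambda(x)=\inf_\pi\,\{J[x,\pi]-\lambda\Theta[\pi]\}\le0 .
\end{equation}
The continuation region is $\mathcal C_\lambda=\{V_\lambda<0\}$, the stopping region is $\mathcal A_\lambda=\{V_\lambda=0\}$, and the free boundary is $\partial\mathcal C_\lambda$. When $T<\infty$, these are the sets at the initial date. A sufficiently smooth cost $g(X_\tau)$ paid at stopping can be absorbed in $f$ by Dynkin's formula. When $T=\infty$, the parameter then has the effect of adding $\lambda/r$ to $g$.

\paragraph{Obstacle problem.}
For $s\in(0,1)$ and an even function $k$ on the unit sphere, let
\begin{equation}\label{stable}
Lu(x)=\frac12\int\big(u(x+y)+u(x-y)-2u(x)\big)\frac{k(y/|y|)}{|y|^{n+2s}}\,dy .
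\end{equation}
For $\lambda>0$, let $u_\lambda$ be the solution of
\begin{equation}\label{obstacle}
\min\{-Lu,\ u-(\varphi-\lambda)\}=0\ \text{ in }\R^n,\qquad u(x)\to0\ \text{ as }|x|\to\infty .
\end{equation}
This is the problem of \cite{CRS}, with the obstacle lowered by $\lambda$. It has no discount, so it is not a special case of (\ref{value}).

\paragraph{Main result.}
For almost every $\lambda$, the free boundaries of both problems are regular outside a closed set of $\HH^{n-2}$ measure zero, and regular everywhere when $n=2$. The proof has three steps.
\begin{itemize}
\item The regions $\mathcal C_\lambda$ are the sublevel sets of a semiconcave function $\Gamma$ (Theorem \ref{thmindex}).
\item For almost every $\lambda$, the critical points of $\Gamma$ on the level $\lambda$ are $\HH^{n-2}$-null, and the rest of the level set is a Lipschitz surface (Theorem \ref{thmlip}).
\item Under additional assumptions, every non-critical point is a regular point of the free boundary (Theorems \ref{thmlevy} and \ref{thmstable}).
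\end{itemize}

\subsection{Outstanding assumptions}
These apply to problem (\ref{value}). All data are Borel, and all bounds are uniform in time and in the control.

\begin{assump}\label{A1}
(Coefficients.) As functions of $x$, the maps $b,\sigma$ and their gradients are Lipschitz with constant $L_0$. The map $j_2$ and its gradient are Lipschitz with constant $\ell(z)$, where $\int(\ell^2+\ell^4)\,d\rho<\infty$. At $x=0$, the quantity $|b|+|\sigma|+\int|j_2|^2d\rho$ is bounded.
\end{assump}

\begin{assump}\label{A2}
(Running Cost.) The function $f$ is bounded, Lipschitz in $x$, and semiconcave in $x$.
\end{assump}

\begin{assump}\label{A3}
(Horizon or Discount.) Either $T<\infty$, or
\[
r>\Lambda:=c_0\Big(L_0+L_0^2+\int(\ell^2+\ell^4)\,d\rho\Big),
\]
where $c_0$ is the dimensional constant in (\ref{drift}) below.
\end{assump}

If the coefficients do not depend on $x$, then $\Lambda=0$ and every $r>0$ is allowed.

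\paragraph{Notations.}
\begin{itemize}
\item $B(x,R)$ is an open ball, $B_R=B(0,R)$, and $\HH^d$ is Hausdorff measure. The positive constants $c,C$ may change from line to line.
\item A function $\Gamma$ on a convex open set $O$ is semiconcave if $\Gamma-C_0|x|^2$ is concave for some $C_0$. Its superdifferential $D^+\Gamma(x)$ is the set of $p$ such that
\begin{equation}\label{super}
\Gamma(y)\le\Gamma(x)+p\cdot(y-x)+C_0|y-x|^2\qquad\text{for all }y\in O.
\end{equation}
Such a function is locally Lipschitz. The sets $D^+\Gamma(x)$ are nonempty, compact and convex, and are upper semicontinuous in $x$ \cite{CS}.
\item $\Sigma=\{x\in O:0\in D^+\Gamma(x)\}$ is the critical set, and $\Sigma_\lambda=\Sigma\cap\{\Gamma=\lambda\}$. Both are closed in $O$.
\end{itemize}

\section{The Index and Some Preliminary Results}

\subsection{Semiconcavity of the index}
Define
\[
\Gamma(x)=\inf\Big\{\frac{J[x,\pi]}{\Theta[\pi]}:\ \Theta[\pi]>0\Big\}.
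\]

\begin{theorem}({\bf Semiconcavity of the Index})\label{thmindex}
Under Assumptions \ref{A1}--\ref{A3}, the function $\Gamma$ is bounded and semiconcave on $\R^n$, and $\mathcal C_\lambda=\{\Gamma<\lambda\}$ for every $\lambda$.
\end{theorem}

Freeze a strategy $\pi$. For $h\ne0$, let $X^+,X^-,X^0$ be the solutions of (\ref{SDE}) started from $x+h$, $x-h$ and $x$. Set
\[
Y=\frac{X^+-X^-}{|h|},\qquad S=\frac{X^++X^--2X^0}{|h|^2}.
\]

\begin{lemma}\label{lemmoment}
There is a constant $C$, independent of $x$, $h$ and $\pi$, such that
\[
\E\int_0^\tau e^{-rt}\big(|Y_t|^2+|S_t|\big)\,dt\le C\,\Theta[\pi].
\]
\end{lemma}

\begin{proof}
Let $\Phi=|Y-Y_0|^4+|S|^2$, which is nonnegative and vanishes at time $0$. Since $|Y_0|=2$,
\begin{equation}\label{YS}
|Y|\le3(1+\Phi)^{1/4},\qquad |Y|^2+|S|\le10(1+\Phi)^{1/2}.
\end{equation}
Suppose that a map $\phi$ and its gradient are Lipschitz with constant $l$. Comparing with the value of $\phi$ at the midpoint of $X^+$ and $X^-$ gives
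\begin{align*}
|\phi(X^+)-\phi(X^-)|&\le l\,|h|\,|Y|,\\
|\phi(X^+)+\phi(X^-)-2\phi(X^0)|&\le l\,|h|^2\big(|Y|^2+|S|\big).
\end{align*}
The terms in $j_1$ cancel from $Y$ and $S$. Hence the drift and diffusion coefficients of $Y$ are bounded by $L_0|Y|$, and its jump coefficient by $\ell|Y|$. The same holds for $S$ with $|Y|^2+|S|$ in place of $|Y|$. Apply It\^o's formula, using (\ref{YS}) and the inequality
\[
|y+v|^4-|y|^4-4|y|^2y\cdot v\le C\big(|y|^2|v|^2+|v|^4\big).
\]
For a dimensional constant $c_0$, and $\Lambda$ as in Assumption \ref{A3}, we obtain
\begin{equation}\label{drift}
d\Phi_t=\beta_t\,dt+dM_t,\qquad \beta_t\le\Lambda(1+\Phi_t),
\end{equation}
where $M$ is a local martingale.

Let $r'>\Lambda$, and let $\tau_m\uparrow\infty$ be bounded stopping times localizing $M$. Since $\Phi_0=0$,
\[
0\le\E\big[e^{-r'(\tau\wedge\tau_m)}\Phi_{\tau\wedge\tau_m}\big]
\le\E\int_0^{\tau\wedge\tau_m}e^{-r't}\big(\Lambda-(r'-\Lambda)\Phi_t\big)\,dt .
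\]
By monotone convergence,
\[
(r'-\Lambda)\,\E\int_0^\tau e^{-r't}\Phi_t\,dt\le\Lambda\,\E\int_0^\tau e^{-r't}\,dt .
\]
If $T=\infty$, take $r'=r$. If $T<\infty$, take $r'=\Lambda+1$ and note that $e^{-r't}$ and $e^{-rt}$ are comparable on $[0,T]$. In both cases the lemma follows from (\ref{YS}).
\end{proof}

\begin{proof}(Theorem \ref{thmindex}.)
If $\Theta[\pi]=0$, then $J[x,\pi]=0$. So $V_\lambda(x)<0$ if and only if some strategy has $\Theta[\pi]>0$ and $J[x,\pi]<\lambda\Theta[\pi]$. This says that $\Gamma(x)<\lambda$.

Now fix $\pi$ with $\Theta[\pi]>0$, and let $F=J[\cdot,\pi]/\Theta[\pi]$. Then $|F|\le\|f\|_\infty$. Comparing with the midpoint again, Assumption \ref{A2} gives
\[
f(X^+)+f(X^-)-2f(X^0)\le C|h|^2\big(|Y|^2+|S|\big).
\]
By Lemma \ref{lemmoment}, $F(x+h)+F(x-h)-2F(x)\le2C_0|h|^2$, with $C_0$ independent of $\pi$. Thus $F-C_0|x|^2$ is midpoint concave and locally bounded, hence concave. An infimum of concave functions is concave.
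\end{proof}

\subsection{Preliminary results}
In the next two lemmas, $\Gamma$ is any semiconcave function on a convex open set $O\subset\R^n$.

\begin{lemma}\label{lemregular}
Let $x_0\in O\setminus\Sigma$ and $\lambda=\Gamma(x_0)$.
\begin{romannum}
\item Near $x_0$, in suitable coordinates, $\{\Gamma=\lambda\}$ is a Lipschitz graph and $\{\Gamma<\lambda\}$ is the region below it.
\item There are a unit vector $e$ and $\delta,c_1>0$ with the following property. Put $y_0=x_0+\delta e$. For every $0<\varrho<\delta$, the ball $B^\varrho=B(y_0,\delta-\varrho/2)$ lies in $O$, and
\[
\Gamma<\lambda-c_1\varrho\quad\text{on }B^\varrho .
\]
Moreover, the function $\psi_\varrho(x)=\big((\delta-\varrho/2)^2-|x-y_0|^2\big)^+$ satisfies
\begin{equation}\label{psi}
\psi_\varrho(x_0+\varrho e)\ge\delta\varrho/4 .
\end{equation}
\end{romannum}
\end{lemma}

\begin{proof}
(i) Separate $0$ from $D^+\Gamma(x_0)$ and use upper semicontinuity. This gives a unit vector $\nu$ with $p\cdot\nu\ge2c$ for all $p\in D^+\Gamma(x)$ and all $x$ near $x_0$. By (\ref{super}) at the point $x+t\nu$, we have $\Gamma(x+t\nu)-\Gamma(x)\ge ct$ for $x$ near $x_0$ and small $t>0$. Since $\Gamma$ is locally Lipschitz, (i) follows.

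(ii) Take $p\in D^+\Gamma(x_0)$ and $e=-p/|p|$. Choose $\delta$ so small that $2\delta C_0\le|p|$ and $B(y_0,\delta)\subset O$. Then (\ref{super}) gives
\[
\Gamma(x)\le\lambda-\frac{|p|}{2\delta}\big(\delta^2-|x-y_0|^2\big).
\]
On $B^\varrho$ the last bracket exceeds $\delta\varrho/2$, so $c_1=|p|/4$ works. Finally, $\psi_\varrho(x_0+\varrho e)=\delta\varrho-3\varrho^2/4$.
\end{proof}

\begin{lemma}\label{lemsard}
For almost every $\lambda$, the set $\{\Gamma=\lambda\}$ has locally finite $\HH^{n-1}$ measure, and $\Sigma_\lambda$ is empty if $n\le2$ and $\HH^{n-2}$-null if $n\ge3$.
\end{lemma}

This is a Sard theorem of a known type; see \cite{PZ} for differences of convex functions in the plane and \cite{BHS} for H\"older classes. Appendix A contains a short proof. Its starting point, the quadratic bound (\ref{clean}), does the work of the cleaning lemmas in \cite{FRS,FR21}.

\section{Free Boundary as a Lipschitz Surface}

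\begin{theorem}({\bf Generic Lipschitz Regularity})\label{thmlip}
Under Assumptions \ref{A1}--\ref{A3}, the following hold for almost every $\lambda$.
\begin{romannum}
\item The free boundary $\partial\mathcal C_\lambda$ has locally finite $\HH^{n-1}$ measure.
\item Near each point of $\partial\mathcal C_\lambda\setminus\Sigma_\lambda$, the set $\mathcal C_\lambda$ is the region below a Lipschitz graph. It has an interior tangent ball at that point.
\item The closed set $\Sigma_\lambda$ is empty if $n\le2$, and $\HH^{n-2}(\Sigma_\lambda)=0$ if $n\ge3$.
\end{romannum}
\end{theorem}

\begin{proof}
By Theorem \ref{thmindex}, $\partial\mathcal C_\lambda\subset\{\Gamma=\lambda\}$. Parts (i) and (iii) are Lemma \ref{lemsard}. Part (ii) is Lemma \ref{lemregular}, the tangent ball being $B(y_0,\delta)$.
\end{proof}

The restriction $n\le2$ in part (iii) is necessary in this generality. The following example is constructed in Appendix B.

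\begin{proposition}\label{propsharp}
There is a problem in $\R^3$ satisfying Assumptions \ref{A1}--\ref{A3} such that, for every $\lambda\in[0,1]$, the set $\mathcal C_\lambda$ fails to be a Lipschitz subgraph near some point of its boundary.
\end{proposition}

Theorem \ref{thmlip} also applies to impulse control. Take $T=\infty$ and time-independent data, with no continuous control. Suppose the state may be moved to any point, at any time, for a fixed cost $K>0$. The value function $v_K$ is the bounded solution of the dynamic programming equation \cite{OS}
\begin{equation}\label{impulse}
v_K(x)=\inf_\tau\E\Big[\int_0^\tau e^{-rt}f(X_t)\,dt+e^{-r\tau}m_K\Big],\qquad m_K=K+\inf_y v_K(y).
\end{equation}
The action region is $\{v_K=m_K\}$.

\begin{corollary}
Under Assumptions \ref{A1}--\ref{A3}, for almost every $K>0$ the continuation region $\{v_K<m_K\}$ has the properties listed in Theorem \ref{thmlip}.
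\end{corollary}

\begin{proof}
Put $\lambda=rm_K$. Since $\E e^{-r\tau}=1-r\Theta$, equation (\ref{impulse}) reads $v_K=m_K+V_\lambda$. So the continuation region is $\mathcal C_\lambda$, and $K=-\inf_yV_\lambda(y)$. The right side is a Lipschitz function of $\lambda$, because $\Theta\le1/r$. It therefore maps the null set of exceptional $\lambda$ to a null set.
\end{proof}

\section{Regularity of the Free Boundary}
In both cases below, Lemma \ref{lemregular}(ii) and a lower bound on the exit time from a ball show that the solution grows at the optimal rate away from a non-critical point. The local theory of the obstacle problem then applies.

\subsection{L\'evy processes with a Brownian part}

\begin{assump}\label{A4}
There is no control, $T=\infty$, $r>0$, and $f=f(x)$. The state is $X=x+Z$, where $Z$ is a L\'evy process with generator $\mathcal Lu=\mathrm{tr}(AD^2u)+b\cdot Du+Iu$. Here $A$ is positive definite,
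\[
Iu(x)=\int\big(u(x+z)-u(x)-Du(x)\cdot z\,1_{|z|<1}\big)\,\rho(dz),
\]
and $\int_{|z|<1}|z|^\beta\rho(dz)<\infty$ for some $\beta\in[1,2)$.
\end{assump}

We use two known results. The first is standard in optimal stopping \cite{PS,LM}. The first entry time into $\mathcal A_\lambda$ is optimal, and $(\mathcal L-r)V_\lambda\ge\lambda-f$ in the sense of distributions, with equality in $\mathcal C_\lambda$.

The second is Caffarelli's theorem \cite{Caf}, in its form for H\"older data \cite{FGS}. Let $U\ge0$ be a $C^{1,1}$ solution of $\Delta U=F1_{\{U>0\}}$ near $x_0\in\partial\{U>0\}$, with $F$ H\"older continuous and $F(x_0)>0$. If $\{U=0\}$ has positive lower density at $x_0$, then $\partial\{U>0\}$ is a $C^{1,\gamma}$ surface near $x_0$, for some $\gamma>0$.

\begin{theorem}\label{thmlevy}
Under Assumptions \ref{A2} and \ref{A4}, the free boundary is a $C^{1,\gamma}$ surface near every point of $\partial\mathcal C_\lambda\setminus\Sigma_\lambda$. Hence, for almost every $\lambda$, it is $C^{1,\gamma}$ outside a closed $\HH^{n-2}$-null set, and everywhere if $n=2$.
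\end{theorem}

\begin{proof}
Assumptions \ref{A1} and \ref{A3} hold, with $\Lambda=0$. Write $V=V_\lambda$ and $U=-V$.

\emph{Step 1, reduction to a local problem.} The function $V$ is bounded, Lipschitz and semiconcave, being an infimum of functions that are uniformly so. Let $v$ be a mollification of $V$. For every $\epsilon>0$ we have $|Iv|\le\epsilon\|D^2v\|_\infty+C_\epsilon$, with $C_\epsilon$ independent of the mollification. Since $(\mathcal L-r)v\ge-C$,
\[
\mathrm{tr}(AD^2v)\ge-C_\epsilon-\epsilon\|D^2v\|_\infty .
\]
Together with the upper bound on $D^2v$ and the positivity of $A$, this bounds $\|D^2v\|_\infty$ when $\epsilon$ is small. So $V\in C^{1,1}$.

For $|z|<1$, the values of the integrand of $IV$ at two points $x,y$ differ by at most
\[
C\min\{|z|^2,\ |z|\,|x-y|\}\le C|z|^\beta|x-y|^{2-\beta}.
\]
The part with $|z|\ge1$ is Lipschitz. Thus $IV$ is H\"older continuous and can be treated as a source term, as in \cite{CG}. Since $D^2U=0$ almost everywhere on $\{U=0\}$,
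\[
\mathrm{tr}(AD^2U)=F1_{\{U>0\}},\qquad F=f-\lambda+b\cdot DV+IV-rV,
\]
and $F$ is H\"older continuous.

\emph{Step 2, quadratic growth.} Let $x_0\in\partial\mathcal C_\lambda\setminus\Sigma_\lambda$, and use the notation of Lemma \ref{lemregular}(ii). Put $x=x_0+\varrho e$ and $\lambda'=\lambda-c_1\varrho$. Let $\tau'$ be the first entry time of $x+Z$ into $\mathcal A_{\lambda'}$, and $\theta$ its exit time from $B^\varrho$. Since $B^\varrho\subset\mathcal C_{\lambda'}$, we have $\tau'\ge\theta$. Using $\tau'$ in the problem with parameter $\lambda$ gives
\[
U(x)\ge-V_{\lambda'}(x)+c_1\varrho\,\E\int_0^{\tau'}e^{-rt}dt\ge c_1\varrho\,\E\int_0^\theta e^{-rt}dt .
\]
For $y\in B^\varrho$ we have $\psi_\varrho(y+z)-\psi_\varrho(y)-D\psi_\varrho(y)\cdot z\ge-|z|^2$, and $0\le\psi_\varrho\le\delta^2$ everywhere. Hence $(\mathcal L-r)\psi_\varrho\ge-C$ in $B^\varrho$, uniformly in $\varrho$. Apply Dynkin's formula on concentric balls increasing to $B^\varrho$. The terminal term tends to zero, so $\psi_\varrho(x)\le C\,\E\int_0^\theta e^{-rt}dt$. By (\ref{psi}),
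\[
U(x_0+\varrho e)\ge c\varrho^2 .
\]

\emph{Step 3, conclusion.} As $\varrho\to0$, the functions $\varrho^{-2}U(x_0+\varrho\,\cdot)$ converge along a subsequence to some $U_0\ge0$. It satisfies $U_0(0)=0$, $U_0(e)>0$ and $\mathrm{tr}(AD^2U_0)\le\max\{F(x_0),0\}$. The strong minimum principle forces $F(x_0)>0$. By Lemma \ref{lemregular}(i), the set $\{U=0\}$ has positive lower density at $x_0$. Caffarelli's theorem now applies after a linear change of variables. The last assertion follows from Theorem \ref{thmlip}.
\end{proof}

\subsection{Stable operators}
We turn to problem (\ref{obstacle}). Assumptions \ref{A1}--\ref{A4} are not used in this subsection.

\begin{assump}\label{A5}
We have $n\ge2$ and $s\in(0,1)$. The function $k$ in (\ref{stable}) is measurable, even, and bounded between two positive constants. The obstacle $\varphi$ is $C^4$ with compact support in $B_R$.
\end{assump}

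Write $U_\lambda=u_\lambda-\varphi+\lambda\ge0$. The contact set $\mathcal A_\lambda=\{U_\lambda=0\}$ is a compact subset of $B_R$, because $u_\lambda\ge0$ and $\lambda>0$.

The following is contained in \cite[Theorem 1.1]{CRS}. Let $x_0\in\partial\mathcal A_\lambda$ be a point where $\mathcal A_\lambda$ has positive lower density. Then either $U_\lambda(x)=o(|x-x_0|^{1+s})$, or
\begin{equation}\label{regularpt}
U_\lambda(x)=c\,\mathrm{dist}(x,\mathcal A_\lambda)^{1+s}+o(|x-x_0|^{1+s})\qquad\text{with }c>0 .
\end{equation}
In the second case $x_0$ is called \emph{regular}. Regular points form a relatively open subset of the free boundary, which is locally a $C^{1,\gamma}$ graph. It is $C^\infty$ if $k$ and $\varphi$ are $C^\infty$ \cite{AR}. Free boundary points that are not regular are called \emph{degenerate}.

Let $Z$ be the stable process with generator $L$, started at $0$. By the standard theory of optimal stopping \cite{PS},
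\[
u_\lambda(x)=\sup_\tau\E\big[(\varphi(x+Z_\tau)-\lambda)1_{\tau<\infty}\big],
\]
and the first entry time of $x+Z$ into $\mathcal A_\lambda$ is optimal. Equivalently,
\begin{equation}\label{Ustable}
U_\lambda(x)=\sup_\tau\big\{\lambda\,\PP(\tau=\infty)-G[x,\tau]\big\},
\end{equation}
where $G[x,\tau]=\varphi(x)-\E[\varphi(x+Z_\tau)1_{\tau<\infty}]$.

The ratios $G[\cdot,\tau]/\PP(\tau=\infty)$ need not be uniformly semiconcave. As in \cite{CG}, it is enough to control them for the optimal choices, and this is possible because we know where those land. For $x\in B_R$, the optimal time belongs to
\[
\mathcal T=\{\tau:\ |Z_\tau|\le2R\text{ on }\{\tau<\infty\}\}.
\]

\begin{lemma}\label{lemescape}
Let $m(y)=(1+|y|)^{-n-2s}$. There is a constant $C$ such that
\[
\E\int_0^\tau m(Z_t)\,dt\le C\,\PP(\tau=\infty)\qquad\text{for all }\tau\in\mathcal T .
\]
\end{lemma}

\begin{proof}
The symbol of $-L$ is at least $c|\xi|^{2s}$, so $Z_t$ has a density bounded by $Ct^{-n/2s}$. As $n>2s$, this bound is integrable at infinity. Therefore
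\begin{equation}\label{green}
\sup_y\E\int_0^\infty m(y+Z_t)\,dt<\infty .
\end{equation}
Likewise, by dominated convergence, $\E\int_0^\infty1_{B_{3R}}(y+Z_t)\,dt\to0$ as $|y|\to\infty$. By the strong Markov property, this expectation is at least a fixed multiple of the probability that $y+Z$ visits $\overline B_{2R}$. Choose $R'>2R$ so that this probability is at most $1/2$ whenever $|y|\ge R'$.

Let $\zeta$ be the exit time of $Z$ from $B_{R'}$, which is almost surely finite. If $\zeta\le\tau$ and $Z$ avoids $\overline B_{2R}$ from time $\zeta$ on, then $\tau=\infty$. Hence
\[
\PP(\zeta\le\tau)\le2\,\PP(\tau=\infty).
\]
Jumps of size greater than $2R'$ occur at some rate $\kappa>0$. Such a jump in $(0,\tau\wedge\zeta]$ can only occur at time $\zeta$. Taking the expected number of these jumps gives $\kappa\,\E[\tau\wedge\zeta]\le\PP(\zeta\le\tau)$. Finally, by (\ref{green}) and the strong Markov property,
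\[
\E\int_0^\tau m(Z_t)\,dt\le\E[\tau\wedge\zeta]+C\,\PP(\zeta\le\tau).
\]
The three bounds prove the lemma.
\end{proof}

\begin{proposition}\label{propindex}
The function
\[
\Gamma(x)=\inf\Big\{\frac{G[x,\tau]}{\PP(\tau=\infty)}:\ \tau\in\mathcal T,\ \PP(\tau=\infty)>0\Big\}
\]
is bounded and semiconcave on $B_R$. For every $\lambda>0$, $B_R\setminus\mathcal A_\lambda=\{\Gamma<\lambda\}$.
\end{proposition}

\begin{proof}
Apply Dynkin's formula at time $\tau\wedge t$ and let $t\to\infty$, using (\ref{green}) and $\E|\varphi(x+Z_t)|\to0$. This gives
\[
G[x,\tau]=-\E\int_0^\tau L\varphi(x+Z_t)\,dt .
\]
Since $\varphi\in C^4_c$, we have $|D^iL\varphi(x+y)|\le Cm(y)$ for $x\in B_R$ and $i=0,1,2$. By Lemma \ref{lemescape}, the functions in the infimum are uniformly bounded in $C^2(B_R)$. So $\Gamma$ is bounded and semiconcave.

If $\Gamma(x)<\lambda$, then $U_\lambda(x)>0$ by (\ref{Ustable}). Conversely, let $x\in B_R$ and $U_\lambda(x)>0$. The optimal time $\tau\in\mathcal T$ is then not almost surely zero, so $\PP(\tau=\infty)>0$ by Lemma \ref{lemescape}. Now (\ref{Ustable}) gives $\Gamma(x)<\lambda$.
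\end{proof}

\begin{proposition}\label{propregular}
For every $\lambda>0$, each point of $\partial\mathcal A_\lambda\setminus\Sigma_\lambda$ is regular.
\end{proposition}

\begin{proof}
Let $x_0$ be such a point. Then $\Gamma(x_0)=\lambda$, and we use the notation of Lemma \ref{lemregular}(ii) with $O=B_R$. Put $x=x_0+\varrho e$ and $\lambda'=\lambda-c_1\varrho$, with $\varrho$ so small that $\lambda'>0$. Let $\tau'\in\mathcal T$ be the first entry time of $x+Z$ into $\mathcal A_{\lambda'}$, and $\theta$ its exit time from $B^\varrho$. Then $\theta\le\tau'$, and $|Z_t|\le2R$ for $t<\theta$. By (\ref{Ustable}) and Lemma \ref{lemescape},
\[
U_\lambda(x)\ge U_{\lambda'}(x)+c_1\varrho\,\PP(\tau'=\infty)\ge c\varrho\,\E\theta .
\]

To bound $\E\theta$, recall from \cite{Get} that the one-dimensional fractional Laplacian of $((l^2-t^2)^+)^s$ on $(-l,l)$ is a constant depending only on $s$. On every line through a point of $B^\varrho$, the function $\psi_\varrho^s$ is a translate of such a profile. Writing (\ref{stable}) in polar coordinates therefore gives $L(\psi_\varrho^s)=-c_L$ in $B^\varrho$, with $c_L>0$ independent of $\varrho$. Dynkin's formula on concentric balls increasing to $B^\varrho$ yields $\psi_\varrho(x)^s\le c_L\,\E\theta$. By (\ref{psi}),
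\[
U_\lambda(x_0+\varrho e)\ge c\varrho^{1+s}.
\]
So $U_\lambda$ is not $o(|x-x_0|^{1+s})$. By Lemma \ref{lemregular}(i), the set $\mathcal A_\lambda$ has positive lower density at $x_0$. Hence (\ref{regularpt}) holds.
\end{proof}

We can now state the result for stable operators.

\begin{theorem}({\bf Generic Regularity for Stable Operators})\label{thmstable}
Under Assumption \ref{A5}, for almost every $\lambda>0$ the free boundary of (\ref{obstacle}) has finite $\HH^{n-1}$ measure, and its degenerate points form a set of $\HH^{n-2}$ measure zero.

If $n=2$, there is an open subset of $(0,\infty)$, of full measure, such that for every $\lambda$ in it all free boundary points are regular. The free boundary is then a finite union of disjoint closed $C^{1,\gamma}$ curves. These curves are $C^\infty$ if $k$ and $\varphi$ are $C^\infty$.
\end{theorem}

\begin{proof}
By Proposition \ref{propindex}, the free boundary is a compact subset of $\{\Gamma=\lambda\}$. By Proposition \ref{propregular}, its degenerate points lie in $\Sigma_\lambda$. The first assertion follows from Lemma \ref{lemsard}.

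If $n=2$, that lemma says that $\Gamma(\Sigma)$ is null. For $\lambda_0>0$ the set $\Sigma\cap\{\Gamma\ge\lambda_0\}=\Sigma\cap\mathcal A_{\lambda_0}$ is compact, so $(0,\infty)\setminus\Gamma(\Sigma)$ is open. For $\lambda$ in this set, the free boundary consists of regular points and is a compact one-dimensional manifold.
\end{proof}

\section{Appendix}

\subsection{Appendix A: Proof of Lemma \ref{lemsard}}
\begin{proof}
The claim on $\HH^{n-1}$ is the coarea formula for the locally Lipschitz function $\Gamma$. For the rest, it suffices to consider $E=\Sigma\cap Q_0$, where $Q_0\subset O$ is a closed cube. Taking $p=0$ in (\ref{super}) at two points gives
\begin{equation}\label{clean}
|\Gamma(y)-\Gamma(z)|\le C_0|y-z|^2\qquad\text{for }y,z\in E .
\end{equation}

This improves at a Lebesgue density point $x$ of $E$. Fix an integer $l\ge1$. For small $\varrho$, every ball of radius $\varrho/l$ centered in $B(x,\varrho)$ meets $E$. So any two points of $E\cap B(x,\varrho)$ are joined by a chain of $l$ steps in $E$, each of length at most $4\varrho/l$. By (\ref{clean}), the values of $\Gamma$ at the two points differ by at most $16C_0\varrho^2/l$. Hence the oscillation of $\Gamma$ on $E\cap B(x,\varrho)$ is $o(\varrho^2)$.

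Divide $Q_0$ into closed dyadic cubes $Q$ of generation $i$, with side $d_i$. Let $\omega_Q$ be the oscillation of $\Gamma$ on $E\cap Q$, with $\omega_Q=0$ if this set is empty. The step functions $\sum_Q d_i^{-2}\omega_Q1_Q$ are essentially bounded, uniformly in $i$, by (\ref{clean}). They tend to zero off $E$, because $E$ is closed, and at the density points of $E$. By dominated convergence, $d_i^{n-2}\sum_Q\omega_Q\to0$.

Let $N_i(\lambda)$ be the number of cubes of generation $i$ that meet $E\cap\{\Gamma=\lambda\}$. Then $\int N_i(\lambda)\,d\lambda\le\sum_Q\omega_Q$. By Fatou's lemma,
\[
\liminf_{i\to\infty}d_i^{\,n-2}N_i(\lambda)=0\qquad\text{for almost every }\lambda .
\]
For $n\ge3$ this gives $\HH^{n-2}(E\cap\{\Gamma=\lambda\})=0$. For $n\le2$ it gives $N_i(\lambda)=0$ for some $i$, so the set is empty.
\end{proof}

\subsection{Appendix B: Proof of Proposition \ref{propsharp}}
\begin{proof}
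Take $b=\sigma=j_1=j_2=0$ and $f=f(x)$, so that $\Gamma=f$. We construct $f$ by a variant of Whitney's example \cite{Whi}.

Let $Q=[0,1]^3$. Since $8^{-1/2}<1/2$, there are homotheties $F_0,\dots,F_7$ of ratio $8^{-1/2}$ that map $Q$ onto disjoint cubes in its interior. Choose a closed ball $B$ in the interior of $Q$, disjoint from these cubes. Let $f_0$ be smooth, supported in the interior of $Q$, and equal to $i/8$ near $F_i(Q)$. On $B$, let it be radial and strictly decreasing from $2$ to $-1$. For a word $w=i_1\cdots i_l$, put $F_w=F_{i_1}\circ\cdots\circ F_{i_l}$, and define
\[
f=\sum_{l\ge0}8^{-l}\sum_{|w|=l}f_0\circ F_w^{-1}.
\]
The Hessians of the individual terms are bounded by $\|D^2f_0\|_\infty$ and have disjoint supports. So $f$ is $C^{1,1}$ with compact support, and Assumption \ref{A2} holds.

Let $\lambda=\sum_{l\ge1}i_l8^{-l}\in[0,1]$ and $w=i_1\cdots i_l$. On $F_w(B)$,
\[
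f-\lambda=8^{-l}\big(f_0\circ F_w^{-1}-\lambda_l\big)\qquad\text{for some }\lambda_l\in[0,1].
\]
Thus $F_w(B)$ contains a closed ball which is a connected component of $\mathcal A_\lambda=\{f\ge\lambda\}$. As $l\to\infty$, these components shrink to a point of $\partial\mathcal C_\lambda$. Near that point, $\mathcal C_\lambda$ cannot be the region below a graph.
\end{proof}

\end{document}
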